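\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}\newcommand{\TT}{\mathbb T}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\MM}{\mathcal M}\newcommand{\HH}{\mathcal H}\newcommand{\KK}{\mathcal K}\newcommand{\LL}{\mathcal L}
\newcommand{\cR}{\mathcal R}\newcommand{\sR}{\mathsf R}\newcommand{\sa}{\mathsf a}\newcommand{\sfb}{\mathsf b}
\newcommand{\la}{\lambda}\newcommand{\om}{\omega}\newcommand{\eps}{\varepsilon}\newcommand{\vs}{\varsigma}
\renewcommand{\Im}{\operatorname{Im}}

\title[Oscillatory motions at every angular momentum]{Oscillatory motions at every angular momentum in the 3 Body Problem with a light body}
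\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the planar 3 Body Problem on a prescribed level of the energy $h<0$ and of the angular momentum $\Theta$. We prove that there is an absolute constant $\epsilon_0>0$ with the following property. If the smallest mass is at most $\epsilon_0$ times the largest one, then \emph{every} such level, including $\Theta=0$, contains oscillatory motions, all sixteen combinations of past and future final motions, and a compact invariant set of positive topological entropy.

For arbitrary masses, equal ones included, the same holds when $\epsilon_0|h|\Theta^2\ge(m_0+m_1+m_2)^5$. Hence, up to scaling, the possible exceptions lie in a compact set of parameters.
\end{abstract}

\maketitle

\section{Introduction}

Three bodies $q_0,q_1,q_2\in\RR^2$ with masses $m_0,m_1,m_2>0$ obey Newton's equations
\[
\ddot q_i=\sum_{j\ne i}m_j\frac{q_j-q_i}{|q_j-q_i|^3},\qquad i=0,1,2.
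\]
Put $M_1=m_0+m_1$ and $M=M_1+m_2$, and let
\[
Q_1=q_1-q_0,\qquad Q_2=q_2-\frac{m_0q_0+m_1q_1}{M_1}
\]
be the Jacobi vectors. Fixing the center of mass, the energy $h$ and the angular momentum $\Theta$, and dividing by rotations, one obtains a five dimensional level $\MM(h,\Theta)$. We ask which of these levels carry oscillatory and chaotic motions.

\medskip\noindent\textbf{Final motions:} By Chazy's classification \cite{Ch}, a solution with $h<0$ which exists for all positive times is of one of four types, up to a relabelling of the bodies.
\begin{itemize}
\item Hyperbolic--elliptic ($HE_3$): $Q_1$ is bounded, $|Q_2|\to\infty$ and $|\dot Q_2|$ has a positive limit.
\item Parabolic--elliptic ($PE_3$): $Q_1$ is bounded, $|Q_2|\to\infty$ and $\dot Q_2\to0$.
\item Bounded ($B$): all mutual distances are bounded.
\item Oscillatory ($OS$): the largest mutual distance is unbounded but does not tend to infinity.
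\end{itemize}
A superscript $\pm$ refers to $t\to\pm\infty$. If $h\ge0$ the moment of inertia is convex, so there are no oscillatory motions. It is natural to expect that this is the only obstruction.

\begin{question}\label{q}
Does every level $\MM(h,\Theta)$ with $h<0$ contain oscillatory motions?
\end{question}

\noindent\textbf{Symbolic dynamics:} Along the oscillatory motions we construct, one body makes infinitely many excursions away from the other two. The heights of these excursions can be prescribed independently of each other, and they play the role of symbols.

\subsection{Main results}

\begin{theorem}\label{thm:main1}
There is an absolute constant $\epsilon_0>0$ such that the following holds. Let $m_0,m_1,m_2>0$, $h<0$ and $\Theta\in\RR$ satisfy
\begin{equation}\label{hyp}
\min_i m_i\le\epsilon_0\max_i m_i\qquad\text{or}\qquad \epsilon_0|h|\Theta^2\ge M^5 .
\end{equation}
Then, for a suitable labelling of the bodies,
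\[
X^-\cap Y^+\cap\MM(h,\Theta)\ne\emptyset\qquad\text{for all}\quad X,Y\in\{OS,B,PE_3,HE_3\}.
\]
The corresponding solutions have no collisions.
\end{theorem}

\begin{theorem}\label{thm:main2}
Assume \eqref{hyp} and use the same labelling. There is $C>0$, depending on the level, with the following property. For every sequence $(R_k)_{k\in\ZZ}$ with $R_k\ge2C$ there are a collision-free solution in $\MM(h,\Theta)$ and increasing times $t_k$, with $t_k\to\pm\infty$ as $k\to\pm\infty$, such that
\[
\sup_t|Q_1|\le C,\qquad |Q_2(t_k)|\le C,\qquad \Big|\max_{[t_k,t_{k+1}]}|Q_2|-R_k\Big|\le C .
\]
Moreover, $\MM(h,\Theta)$ contains a compact invariant set of positive topological entropy.
\end{theorem}

The first alternative in \eqref{hyp} involves neither $h$ nor $\Theta$, and it leaves the intermediate mass free. It covers a light body near a binary star, a star with two planets, and everything in between. For these masses Question \ref{q} is settled: \emph{$\MM(h,\Theta)$ contains oscillatory motions if and only if $h<0$}. Since planar solutions are also spatial ones, the same holds in space for every angular momentum vector.

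We do not answer Question \ref{q} in full. Normalize $M=1$ and $h=-1$. The parameters which violate \eqref{hyp} lie in a compact subset of $\{m_i>0\}\times\RR$, where the problem has no small parameter, and we make no claim about them. We do not compute $\epsilon_0$, and we do not prove that our invariant sets are hyperbolic.

\subsection{Literature}

\noindent\textbf{Oscillatory motions:} The first examples are due to Sitnikov \cite{Si}. Alekseev \cite{Al} and Moser \cite{Mos} explained them by symbolic dynamics. For the restricted planar circular problem see \cite{LS,GMS}, and see \cite{GK} for the Hausdorff dimension of these motions. Hu and Wu \cite{HW} treat the restricted planar elliptic problem for all masses and eccentricities. In a restricted isosceles model, Paradela and Terracini \cite{PT} obtain oscillatory motions for almost every angular momentum.

For the planar problem with three positive masses, conditional or partial results were given by Robinson \cite{Ro} and Xia \cite{Xia}. Moeckel \cite{Moe} found oscillatory motions near triple collision, for an open set of masses and sufficiently small $\Theta\ne0$. The closest earlier work is that of Guardia, Mart\'in, Paradela and Seara \cite{GMPS}. They obtain the sixteen combinations when $m_0\ne m_1$ and $|\Theta|$ exceeds a threshold which depends on the masses. Theorem \ref{thm:main1} contains their Theorem 1.3. It removes the condition $m_0\neq m_1$, makes the threshold uniform, and removes the threshold altogether when one body is light. To our knowledge, Question \ref{q} had not been answered for any triple of positive masses.

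\medskip\noindent\textbf{Symbolic dynamics:} Both \cite{Moe} and \cite{GMPS} construct symbolic dynamics on their levels. The invariant set of \cite{GMPS} is hyperbolic, and Guardia and Paradela \cite{GP} found symplectic blenders in the same regime. Theorem \ref{thm:main2} gives less geometric information, but it holds on many more levels.

\subsection{The Moser approach}

Orbits of type $PE_3^\pm$ form the stable and unstable manifolds of an invariant set at infinity \cite{Mc,Ro}. Moser's method consists in showing that these manifolds cross, and then following orbits which pass repeatedly near a crossing. In the planar problem each passage also changes the shape and orientation of the inner ellipse. Thus one must keep this ellipse, during infinitely many passages, in a region where the crossing is known to exist. In \cite{GMPS} this is achieved by an isolating block built from two scattering maps, which requires sharp asymptotic formulas. We use two other confinement mechanisms, which need much less information.

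\section{Outline of the proof}

\subsection{The excursion property and the two regimes}

\begin{definition}\label{def:E}
A level has the \emph{excursion property} if, for some labelling, there are constants $C>2R_*>0$ and compact sets $\KK^\pm$ of initial conditions of collision-free half-orbits of type $HE_3^\pm$ such that the following holds. For every sufficiently long finite sequence $R_1,\dots,R_n\ge2C$ there is an orbit segment from $\KK^-$ to $\KK^+$ along which:
\begin{enumerate}
\item[(a)] all mutual distances are at least $1/C$, and $|Q_1|\le C$;
\item[(b)] the set $\{|Q_2|>R_*\}$ consists of $n$ time intervals, the maximum of $|Q_2|$ on the $k$-th one is within $C$ of $R_k$, and the complementary intervals have length at most $C$;
\item[(c)] $-2M\le|Q_2|^2\frac{d^2}{dt^2}|Q_2|\le-M/2$ whenever $|Q_2|\ge R_*$.
\end{enumerate}
\end{definition}

The size of the largest parabola which the third body can describe around a circular binary $\{0,1\}$ is measured by
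\begin{equation}\label{def:H}
\HH_{01}=\Big(\frac M{M_1}\Big)^{1/3}\frac1{m_2}\left(\frac{m_0m_1}{M_1}+\sqrt{\frac{2|h|\Theta^2}{m_0m_1M_1}}\right).
\end{equation}
We define $\HH_{12}$ by permuting the indices. The first term in \eqref{def:H} is present even for $\Theta=0$, because the binary may rotate against the third body.

\begin{theorem}[Hierarchical regime]\label{thm:hier}
There is an absolute constant $\HH_*$ such that every level with $h<0$ and $\HH_{01}\ge\HH_*$ has the excursion property, whatever the masses.
\end{theorem}

\begin{theorem}[Planetary regime]\label{thm:plan}
Let $0<\beta\le1$. A level with $h<0$ has the excursion property if $m_1/m_0$, $|m_2/m_1-\beta|$ and $|h|\Theta^2/(m_0^2m_1^3)$ are small enough in terms of $\beta$.
\end{theorem}

\subsection{Proof of Theorems \ref{thm:main1} and \ref{thm:main2}}

We first show that \eqref{hyp} implies the excursion property if $\epsilon_0$ is small. Otherwise there is a sequence of levels without this property, normalized by $1=m_0\ge m_1\ge m_2$, along which $m_2\to0$ or $|h|\Theta^2\to\infty$. Theorem \ref{thm:hier}, applied to the pairs $\{0,1\}$ and $\{1,2\}$, shows that
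\[
\HH_{01}\ge\frac{m_1}{2m_2}+\sqrt{|h|\Theta^2}\qquad\text{and}\qquad \HH_{12}\ge(2m_1)^{-1/3}\sqrt{|h|\Theta^2/m_1^3}
\]
are bounded. The first bound gives $m_2\to0$, $m_1\to0$ and, along a subsequence, $m_2/m_1\to\beta\in(0,1]$. The second one then gives $|h|\Theta^2/m_1^3\to0$. This contradicts Theorem \ref{thm:plan}.

Now assume the excursion property and write $r=|Q_2|$. By (c), on an excursion of height $r_{\max}$ the function $r$ is concave and
\[
M(1/r-1/r_{\max})\le\dot r^2\le4M/r .
\]
So excursions of bounded height have bounded duration, and they cross $r=R_*$ with speed bounded below. By (a) and conservation of energy, the states with bounded $r$ lie in a compact subset of the level.

Take a sequence $(R_k)$, finite or infinite in each direction. Consider the segments associated with its truncations, put the origin of time at the start of the excursion $k=0$, and extract a convergent subsequence. The limit orbit has the prescribed excursions. At a finite end it reaches $\KK^\pm$ and is of type $HE_3$. At an infinite end it is of type $B$ or $OS$, according to whether $(R_k)$ is bounded there. Finally, let the last entry at a finite end tend to infinity along the approximations. In the limit, $r$ is eventually monotone and $\dot r^2\le4M/r$. Then (c) forces $r\to\infty$, so this end is of type $PE_3$. The two ends are chosen independently. This proves Theorem \ref{thm:main1} and the first part of Theorem \ref{thm:main2}.

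The orbits with all $R_k\in\{3C,7C\}$ lie in a compact invariant set, and their consecutive excursions start at most a time $T_*$ apart. Suppose that two of them start an excursion at $t=0$ and that their functions $r$ stay within $C/4$ of each other on $[0,nT_*]$. By concavity their excursions correspond one to one, so their first $n$ symbols agree. Hence the entropy is at least $T_*^{-1}\log2$. \qed

\subsection{Outline of the remaining steps}

\noindent\emph{Step 0: Coordinates} (Section \ref{sec:coord}). We use the Poincar\'e variables of \cite{GMPS}, scaled so that the equations are uniform in the masses.

\smallskip\noindent\emph{Step 1: Long excursions} (Section \ref{sec:far}). In place of a parabolic Lambda lemma we solve a boundary value problem, in the spirit of Shilnikov \cite{Sh}.

\smallskip\noindent\emph{Step 2: The hierarchical regime} (Sections \ref{sec:hier} and \ref{sec:split}). Here the splitting is exponentially small. Following Lazutkin \cite{La} we measure it near a complex singularity of the parabola, and following Sauzin \cite{Sa} we use the transport equation satisfied by a difference of actions. Matched half-orbits, and excursions parameterized by both end phases, are also used in \cite{HW} for the restricted problem. We read the transport equation as a Beltrami equation. This gives bounds which are rough but uniform in the masses. The inner ellipse is then confined by minimizing an action with constraints, as in \cite{Ma,Be}. The a priori bound we need is of the kind known for minimizers of time dependent Lagrangians \cite{EKMS}.

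\smallskip\noindent\emph{Step 3: The planetary regime} (Section \ref{sec:plan}). Here the two Kepler orbits cross. Chaos caused by close encounters is classical, see \cite{BM}. We use only the logarithmic singularities which collisions produce in the Melnikov potential. They allow us to steer the orbital elements in every direction.

\smallskip We use twice the Earle--Hamilton theorem \cite{EH}: \emph{a holomorphic map from an open ball of a complex Banach space into a smaller concentric ball has a unique fixed point, which is the limit of the iterates}. In particular, the fixed point is holomorphic in holomorphic parameters.

\section{Coordinates adapted to all masses}\label{sec:coord}

\subsection{The reduced Hamiltonian}

A reflection exchanges $\MM(h,\Theta)$ and $\MM(h,-\Theta)$, so the sign of $\Theta$ is at our disposal. Put $\sigma_0=m_1/M_1$, $\sigma_1=1-\sigma_0$ and
\[
a_*=\frac{m_0m_1}{2|h|},\quad L_0=\frac{m_0m_1}{M_1}\sqrt{M_1a_*},\quad G_0=\Theta-L_0,\quad p_*=\frac{MG_0^2}{m_2^2M_1^2}.
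\]
Thus $a_*$ and $L_0$ are the radius and the angular momentum of a circular binary of energy $h$, and $p_*$ is the parameter of an outer parabola of angular momentum $G_0$. Assume $G_0\ne0$ and set
\begin{gather*}
s=\frac{L_0}{G_0},\quad \vs=\operatorname{sign}s,\quad \delta=\frac{a_*}{p_*},\quad \om=\sqrt{\frac{M_1}{M\delta^3}},\\
\mu=\frac{m_2}M,\quad\nu=\frac\mu\om,\quad\eps=\frac\mu{\om^2}.
\end{gather*}
From the definitions,
\begin{equation}\label{rel}
\om=\frac M{M_1}\Big(\frac{m_0m_1}{m_2M_1|s|}\Big)^3,\quad \delta\le\om^{-2/3},\quad |s|\mu=\sigma_0\sigma_1\sqrt{\frac{\delta M_1}M}\le\om^{-1/3}.
\end{equation}

Take $L_0$ as the unit of action and $\sqrt{a_*^3/M_1}$ as the unit of time. Write $|Q_2|=p_*r$. Let $x\in\CC$ be the vector $Q_1/a_*$ in the frame whose real axis points along $Q_2$. Let $(\ell,L,\varpi,\Gamma)$ be the Delaunay variables of the binary in this frame, with $\Gamma>0$, and put
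\[
\la=\ell+\varpi,\qquad z=\eta=\sqrt{L-\Gamma}\,e^{i\varpi},\qquad\xi=\bar\eta .
\]
Then $x$ and $\bar x$ are analytic in $(\la,L,\eta,\xi)$ for $|z|^2<L$, also at $z=0$ \cite{Fe}. In complex domains $\eta$ and $\xi$ are independent, and $z$ stands for the pair. The Liouville form is
\[
\vartheta=L\,d\la+i\xi\,d\eta+|s|^{-1}y\,dr
\]
up to an exact form, and the level is $H=-1/2$, where
\begin{equation}\label{ham}
H=-\frac1{2L^2}+\frac E{|s|\om}-\eps V,\quad E=\frac{y^2}2+\frac{\gamma^2}{2r^2}-\frac1r,\quad\gamma=1+s(1-L+\eta\xi).
\end{equation}
The potential is
\[
V=\frac1{\sigma_0\sigma_1\delta^2}\left(\frac{\sigma_1}{|r+\sigma_0\delta x|}+\frac{\sigma_0}{|r-\sigma_1\delta x|}-\frac1r\right).
\]
It is analytic also at $\sigma_0=0$. The $n$-th term of its Legendre expansion, $n\geq 2$, has the mass factor $\sigma_1^{n-1}+(-1)^n\sigma_0^{n-1}\in[-1,1]$. Hence $r^3V$ is holomorphic and bounded, uniformly in $\sigma_0$, when $\Im\la$, $L-1$, $\eta$, $\xi$ and $\delta/r$ are small. Moreover
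\begin{equation}\label{quad}
r^3V=V_2+O(\delta/r),\qquad V_2=\tfrac14x\bar x+\tfrac38(x^2+\bar x^2).
\end{equation}
With $\Omega=\vs\gamma/(\om r^2)$, the equations of motion are
\begin{equation}\label{eom}
\begin{aligned}
\dot\la&=L^{-3}-\Omega-\eps V_L,&\dot L&=\eps V_\la,\\
\dot\eta&=-i\Omega\eta+i\eps V_\xi,&\dot\xi&=i\Omega\xi-i\eps V_\eta,\\
\dot r&=y/\om,&\dot y&=(\gamma^2r^{-3}-r^{-2})/\om+|s|\eps V_r .
\end{aligned}
\end{equation}
On the pericenter section $\Sigma=\{y=0,\ \dot y>0\}$ of the level, $(\la,L,z)$ are local coordinates.

\subsection{The first order in $\mu$}\label{sec:first}

Let $U$ be the time from pericenter and $f$ the true anomaly of the Kepler problem $E$. The classical elements $U$, $E$, $\tilde\la=\la+\vs f$, $L$, $\tilde z=ze^{i\vs f}$ are canonical. If $\tilde V$ denotes $V$ in these variables, then
\begin{equation}\label{elements}
\dot L=\eps\,\partial_{\tilde\la}\tilde V,\qquad\dot{\tilde z}=i\eps\,\partial_{\tilde\xi}\tilde V .
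\end{equation}
Here $\tilde V$ depends on $\tilde\xi$ also through $\gamma$. On $\Sigma$ we have $\tilde z=z$. As $(1/r,y)\to0$,
\[
e^{if}=(\gamma^2/r-1+i\gamma y)(1+2E\gamma^2)^{-1/2}\to-1 .
\]
Consider a family of parabolic half-orbits, holomorphic in $\mu$, along which $(1/r,y,L,z)$ converges uniformly. Differentiate at a finite time and then pass to the limit by Weierstrass' theorem. This shows that, to first order in $\mu$, the total change of $(L,\tilde z)$ is the integral of \eqref{elements} along the unperturbed parabola.

\section{The manifold at infinity and the long excursions}\label{sec:far}

In this section $(s,\om,\delta,\sigma_0,\mu)$ are independent parameters. They vary near a fixed base value, on which all constants may depend. The values $\mu=0$ and $\sigma_0=0$ are allowed. At the base value we assume the following.

\smallskip\noindent\textbf{(P)} Over an open set $\mathcal U\subset\TT\times\{|z|<1\}$ there are two analytic graphs $L=L^\pm(\la,z)$ in $\Sigma$. For $\pm t>0$ their orbits are collision-free, stay in the domain of the coordinates and have $\pm y>0$. As $t\to\pm\infty$, locally uniformly on $\mathcal U$,
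\[
r\to\infty,\qquad y\to0,\qquad z\to-z^\pm(\la,z),\qquad\text{with }|z^\pm|<1 .
\]
The maps $z^\pm(\la,\cdot)$ are embeddings.

\smallskip Fix a compact set of triples $(\la,\hat\la,z)\in\TT^2\times\CC$ such that $(\la,z)\in\mathcal U$ and the equation $z^-(\hat\la,\hat z)=z^+(\la,z)$ has a solution with $(\hat\la,\hat z)\in\mathcal U$. Define
\[
\cR_\infty(\la,\hat\la,z)=\big(L^+(\la,z),L^-(\hat\la,\hat z),\hat z\big).
\]

\begin{theorem}\label{thm:far}
After shrinking $\mathcal U$, property {\rm(P)} persists for nearby parameters, and $L^\pm,z^\pm$ depend continuously on them. The following statements hold uniformly in these parameters.
\begin{enumerate}
\item For real lifts of the above triples with $T=\hat\la-\la$ large, there is an orbit from a point $(\la,L,z)\in\Sigma$ to its next intersection $(\hat\la,\hat L,\hat z)$ with $\Sigma$. The function $\cR(\la,\hat\la,z)=(L,\hat L,\hat z)$ is invariant under a simultaneous shift of $\la$ and $\hat\la$ by $2\pi$. Both $\cR$ and $\cR_\infty$ are holomorphic in $(\la,\hat\la,z,\mu)$ on a complex neighborhood of fixed width. There, $\cR-\cR_\infty\to0$ uniformly as $T\to\infty$.
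\item These orbits stay uniformly away from collisions and have bounded $x$. For each large $R_*$ they satisfy {\rm(c)}. For large $T$, the set $\{|Q_2|>R_*\}$ is one interval whose complement has bounded length. Moreover $\max r=\mathsf r(T)+O(1)$, where $\mathsf r$ is Lipschitz and tends to infinity.
\item On one side of the graph $L=L^\pm$, all points close enough to it have collision-free half-orbits of type $HE_3^\pm$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first work on the sections $r=R$, with $R$ large. Let $z$ be in a complex neighborhood of a compact disc of $\{|z|<1\}$, and let $1/r$ and $y$ be small. The energy equation determines $L=1+O(|y|^2+|r|^{-1})$. By \eqref{eom}, $\dot\la=1+O(|y|^2+|r|^{-1})$ and $\ddot\la=O(r^{-3})$. With $\la$ as time and $c_0=\om^{-2}$, we get holomorphic equations
\begin{equation}\label{far}
r''=-c_0r^{-2}+O\big(|r|^{-3}+|r'|^2|r|^{-2}\big),\qquad z'=O(r^{-2}).
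\end{equation}

\emph{The boundary value problem.} Let $T\ge R^{3/2}$. Let $\bar r\ge R$ solve $\bar r''=-c_0\bar r^{-2}$ on $[\la,\hat\la]$, with value $R$ at both ends. For $T=\infty$ take the solution of zero energy. Then $\bar r'^2\le2c_0/\bar r$ and $\int\bar r^{-2}=O(R^{-1/2})$. Write $r=\bar r+\varphi$. Prescribe complex boundary values of $\varphi$ of modulus at most $1$, and the initial value $z_0$ of $z$. On the ball
\begin{equation}\label{ball}
\sup|\varphi|<R^{1/2},\qquad\sup\bar r^{1/2}|\varphi'|<1,\qquad\sup|z-z_0|<\epsilon,
\end{equation}
with $\epsilon$ small and fixed, equations \eqref{far} read
\[
\varphi''-2c_0\bar r^{-3}\varphi=O(\bar r^{-3}),\qquad z'=O(\bar r^{-2}).
\]
Insert an element of the ball in the right hand sides and solve, taking the bounded solution if $T=\infty$. Constants are barriers for the real and imaginary parts of $\varphi$, so the maximum principle gives $\varphi=O(1)$. Hence $\varphi''=O(\bar r^{-3})$. Interpolation on intervals of length comparable to $\bar r^{3/2}$ gives $\varphi'=O(\bar r^{-3/2})$. Also $z-z_0=O(R^{-1/2})$. For $R$ large, the Earle--Hamilton theorem yields a unique solution in \eqref{ball}. It is holomorphic in the data and in $\mu$, and real for real data. It satisfies item 2 with $\mathsf r(T)=\max\bar r$. The backward problem with $T=\infty$ is identical.

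\emph{The two sides.} Fix $(\la,z)$ on $r=R$, and let the initial value of $r'$ range over $(0,y_1]$, where $y_1$ is small and independent of $R$. While $r'>0$ we have $-2c_0\le r^2r''\le-c_0/2$. So $\int r^{-2}=O(y_1)$, and $z$ stays in its domain. The function $r'^2-4c_0/r$ does not decrease, and $r'^2-c_0/r$ does not increase. There are three cases.
\begin{itemize}
\item $r'$ vanishes in finite time. This condition is open and holds for small initial speeds.
\item $r'$ has a positive limit. This means that $r'^2>4c_0/r$ at some time, so it is open, and it holds for the initial speed $y_1$.
\item $r\to\infty$ and $r'\to0$.
\end{itemize}
In the last case $r'^2\le4c_0/r$, and \eqref{far} gives $r'^2=2c_0/r+O(r^{-2})$. Integrating $(r^{3/2})'$, we find $\varphi=O(1)$ and $\varphi'=O(\bar r^{-3/2})$. So the orbit is the unique solution with $T=\infty$. By connectedness, all larger initial speeds belong to the second case. This is item 3.

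\emph{The limit.} Let $T\to\infty$. Near either end, every subsequential limit of the solutions solves the problem with $T=\infty$. The variation of $z$ over $\{\bar r\ge R'\}$ is $O(R'^{-1/2})$, so the two limit half-orbits have the same asymptotic value of $z$. This determines the arrival value $\hat z$, because the map from $\hat z$ to the asymptotic value is $O(R^{-1/2})$-close to the identity on a complex domain. Thus the end points converge, uniformly on real data. Since $r'\ne0$ at the ends, we may follow the flow for a short complex time back to $r=R$. This exchanges the complex boundary values of $\varphi$ for complex values of $\la$ and $\hat\la$. Vitali's theorem then gives item 1 on the sections $r=R$.

Finally, by (P) the flow carries neighborhoods of the two graphs in $\Sigma$ onto open subsets of $r=R$. It does so in bounded time and by analytic diffeomorphisms. By the uniqueness just proved, the graphs go to the solutions with $T=\infty$. Being a graph over $(\la,z)$, or over $(\la,\hat\la,z)$, is a $C^1$-open condition on compact sets. So all the statements transfer to $\Sigma$.
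\end{proof}

\section{The hierarchical regime}\label{sec:hier}

Take $\Theta\le0$ if $|\Theta|\le3L_0$, and $\Theta>0$ otherwise. Then $|G_0|\ge(|\Theta|+L_0)/2$, and by \eqref{rel},
\begin{equation}\label{srange}
s\in[-1,-\tfrac14]\cup(0,\tfrac12),\qquad\om\ge\HH_{01}^3/8 .
\end{equation}
In Sections \ref{sec:hier} and \ref{sec:split}, the symbols $O$, $o$, $\lesssim$ and $\asymp$ refer to $\om\to\infty$ and are uniform in $s$ and in the masses.

\subsection{The invariant manifolds and their splitting}

When (P) holds, we use $(\la,z^-)$ as coordinates in place of $(\la,z)$, and we define
\[
f_\la=z^+(\la,\cdot)\circ z^-(\la,\cdot)^{-1},\qquad D(\la,z^-)=L^--L^+,\qquad K=L-L^- .
\]
At the zeros of $D$, the maps $f_\la$ give the scattering maps studied in \cite{GMPS}.

\begin{theorem}\label{thm:split}
For $\om$ large, {\rm(P)} holds on the product of $\TT$ with a fixed disc around $z=0$. In the $z^-$-plane there is an annulus $\mathbb A$ with coordinates $(g,J)\in\TT\times[-1,1]$, and there are real numbers $\alpha$, $I_0$, $\kappa$ with $I_0\asymp\om^{-1}$ and $|\kappa|\asymp\mu\om^{-2}$, such that the following holds.
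\begin{enumerate}
\item $(\la,K,g,J)$ is a chart of $\Sigma$ which contains both graphs over $\TT\times\mathbb A$. In it, the form $\vartheta-(K+1)d\la+I_0(2+J)dg$ is exact.
\item In the $C^1$ norm of the variables $(g,J)$,
\[
f_0(g,J)=(g+\alpha+\kappa J,J)+o(\kappa),\qquad\|f_\la-f_0\|\le\mu e^{-0.33\om}.
\]
\item $|D|\le\mu e^{-0.16\om}$ on $\TT\times\mathbb A$. Let $z^-:[0,2\pi]\to\mathbb A$ be a path of diameter at most $e^{-0.3\om}$. Then there are $N\ge\mu e^{-0.34\om}$ and $\la_1$ such that, uniformly in $\la\in[0,2\pi]$,
\[
\int_0^\la D(t,z^-(t))\,dt=N\cos(\la-\la_1)+\mathrm{const}+o(N).
\]
\end{enumerate}
\end{theorem}

The proof is deferred to Section \ref{sec:split}.

\subsection{Construction of the excursions: Proof of Theorem \ref{thm:hier}}

Fix a level with $\om$ large and apply Theorem \ref{thm:far}. In the above chart, $\cR_\infty$ reads
\[
K=-D,\qquad \hat K=0,\qquad (\hat g,\hat J)=f_\la(g,J).
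\]
Define $v$ by $\hat g=g+\alpha+\kappa v$. By item 2, for $T$ large or infinite we can parameterize the excursions by $(\la,\hat\la,g,v)$ with $|v|\le1/2$. The difference between the values of $\vartheta$ at the two ends of an excursion is the differential of its action. By item 1, there is therefore a function $S(\la,\hat\la,g,v)$ with
\begin{equation}\label{dS}
dS=\kappa^{-1}(\hat J\,d\hat g-J\,dg)-(I_0\kappa)^{-1}(\hat K\,d\hat\la-K\,d\la).
\end{equation}
It is $2\pi$-periodic in $g$, and under a simultaneous shift of $\la$ and $\hat\la$. As $T\to\infty$, $dS$ converges uniformly to the differential of a periodic function $S_\infty(\la,g,v)$, with
\[
\partial_gS_\infty=\frac{\hat J-J}\kappa=o(1),\quad\partial_vS_\infty=\hat J=v+o(1),\quad\partial_\la S_\infty=-\frac D{I_0\kappa}=O(e^{-0.15\om}).
\]

For fixed $(g,v)$, item 2 shows that $J$, $\partial_gS_\infty$ and $\partial_vS_\infty$ vary with $\la$ by $O(\om^2e^{-0.33\om})$. So item 3 applies. Let $S^{[1]}(g,v)$ be the first Fourier coefficient of $S_\infty$ in $\la$. We get
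\begin{equation}\label{well}
S_\infty=\mathrm{const}(g,v)-2|S^{[1]}|\big(\cos(\la-\la_*)+o(1)\big),\qquad|S^{[1]}|\ge e^{-0.34\om}.
\end{equation}
Here $\la_*(g,v)$ is a smooth lift of $\pi-\arg S^{[1]}$ to $g\in\RR$. Moreover
\[
|\nabla\la_*|\le|\nabla S^{[1]}|/|S^{[1]}|\le e^{0.02\om}.
\]
It follows that $S_\infty(\la_*+\theta,g,v)-v^2/2$ has gradient $o(1)$ in $(\theta,g,v)$.

Let $N_1,\dots,N_n$ be large integers. For $|v_k|\le1/2$ and $|\theta_k|\le\pi/2$, $0\le k\le n$, put $g_0=0$ and
\[
g_{k+1}=g_k+\alpha+\kappa v_k,\qquad\la_k=\la_*(g_k,v_k)+\theta_k+2\pi(N_1+\dots+N_k).
\]
On this compact box we minimize
\[
\mathcal A=\epsilon_-\la_0+\sum_{k=0}^{n-1}S(\la_k,\la_{k+1},g_k,v_k)+S_\infty(\la_n,g_n,v_n)+\epsilon_+\la_n .
\]
Absorb the terms with $\epsilon_\pm$ in the summands of index $0$ and $n$. The $k$-th summand is then a function of $(g_k,v_k,\theta_k,v_{k+1},\theta_{k+1})$, periodic in $g_k$ for $0<k<n$. Take $\epsilon_\pm\ne0$ small and all $N_k$ large, in terms of the level only. Then the gradient of the $k$-th summand is as close as we wish to that of $S_\infty(\la_*+\theta_k,g_k,v_k)$. In particular the summand equals $v_k^2/2+F_k$, with $|\nabla F_k|\le\epsilon$ and $\epsilon=o(1)$. We claim that a minimizer is interior.

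If $\theta_k=\pm\pi/2$, then by \eqref{well} replacing $\theta_k$ by $0$ lowers $\mathcal A$. So this does not happen.

Suppose that $v_k=1/2$; the case $v_k=-1/2$ is symmetric. Let $m=\lceil20\pi/|\kappa|\rceil$ and assume $n\ge2m$. For every $j$,
\[
\partial_{v_j}\mathcal A=v_j+O(\epsilon)+\kappa\sum_{i>j}\partial_gF_i .
\]
Hence $\partial_{v_j}\mathcal A-\partial_{v_k}\mathcal A=v_j-v_k+O(\epsilon)$ when $|j-k|\le m$. By minimality, $\partial_{v_k}\mathcal A\le0$, and $\partial_{v_j}\mathcal A\ge0$ unless $v_j=1/2$. So $v_j\ge0.4$ on a block of $m$ consecutive indices.

Lower each of these $v_j$ by $2\pi/(m|\kappa|)\in[0.09,0.1]$. The sum of the terms $v_j^2/2$ drops by at least $m/40$. Inside the block the angles $g_j$ move by at most $2\pi$, and after it they move by exactly $2\pi$. By periodicity, $\sum F_j$ changes by $O(m\epsilon)$. For $\om$ large this lowers $\mathcal A$, which is a contradiction.

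Thus the minimizer is a critical point in the variables $g_1,\dots,g_{n+1},\la_0,\dots,\la_n$. By \eqref{dS}, each excursion ends where the next one starts, so together they form an orbit segment. At its initial and final points,
\[
L-L^-=-I_0\kappa\epsilon_-\qquad\text{and}\qquad L-L^+=I_0\kappa\epsilon_+,
\]
respectively. For suitable signs of $\epsilon_\pm$, these two equations define the compact sets $\KK^\pm$, by item 3 of Theorem \ref{thm:far}. Finally, $\la_k-\la_{k-1}-2\pi N_k$ is bounded. By item 2 of Theorem \ref{thm:far}, the choice of $N_k$ prescribes the $k$-th height up to a bounded error, and (a), (b), (c) hold. \qed

\section{The splitting of the invariant manifolds: Proof of Theorem \ref{thm:split}}\label{sec:split}

\subsection{Complex parabolic half-orbits}

Put $\tau=ry$ and $E=|s|\nu w$. On the level, $L$ and $r$ are determined by
\begin{equation}\label{alg}
L^{-2}=1+2\eps(w-V),\qquad r=\tfrac12(\tau^2+\gamma^2)-|s|\nu wr^2 .
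\end{equation}
From \eqref{eom} we obtain
\begin{equation}\label{tauw}
\om\dot\tau=\frac{1+|s|\nu(2wr+r^2V_r)}r,\qquad\om\dot w=\frac\tau rV_r-\frac{\vs\gamma}{r^2}(V_\la+i\eta V_\eta-i\xi V_\xi).
\end{equation}
In this subsection $\nu$ is an independent complex parameter and $\eps=\nu/\om$. The unperturbed parabola with $\gamma=1$ is described by
\[
\rho=\frac{1+\tau^2}2,\qquad u=\frac\tau2+\frac{\tau^3}6,\qquad\chi=\Big(\frac{1+i\tau}{1-i\tau}\Big)^{\vs}.
\]
We regard $\tau$, $\rho$ and $\chi$ as functions of $u$ on the plane slit along $\pm i[1/3,\infty)$. Then $d\tau/du=1/\rho$ and $d\log\chi/du=i\vs/\rho^2$. We remove the rotation of the frame by setting
\[
a=\chi\eta,\qquad b=\xi/\chi .
\]

Let $u_*\in i(-1/3,1/3)$, $d=1/3-|u_*|$, $\sR(t)=|\rho(u_*+t)|$ and $\sR_0=\sR(0)\le1/2$. Then $\sR\asymp(d+|t|)^{1/2}$ for $|t|\le1$, and $\sR\asymp|t|^{2/3}$ for $|t|\ge1$. Hence
\begin{equation}\label{ints}
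\begin{gathered}
\int_\RR\sR^{-2}\lesssim\log\frac1{\sR_0},\qquad\int_\RR\sR^{-3}\lesssim\frac1{\sR_0},\qquad\int_\RR\sR^{-4}\lesssim\frac1{\sR_0^2},\\
\int_{|t|}^\infty(1+\sR^{1/2})\sR^{-5}\lesssim\sR(t)^{-3}.
\end{gathered}
\end{equation}
We state all estimates for $\vs\Im u_*\ge0$. In the other case the roles of $a$ and $b$ are exchanged. On the disc $|u-u_*-t|<(d+|t|)/4$ we have
\[
|\rho|\asymp\sR,\qquad |\tau|\lesssim1+\sR^{1/2},\qquad |\chi|\asymp\min(1,\sR).
\]

\begin{lemma}\label{lem:half}
There are absolute constants $C$ and $\varrho>0$, with $C\varrho^2$ small, such that the following holds when $q=(|\nu|+\om^{-1})\sR_0^{-2}\le\varrho^3$. Let
\[
|\Im\la_0|<\varrho,\qquad |u_0-u_*|<d/10,\qquad |a_0|<2\varrho\sR_0,\qquad |b_0|<2\varrho .
\]
There are two half-orbits, defined for $\la=\la_0+\om t$ with $\pm t\ge0$, such that $(u,a,b)=(u_0,a_0,b_0)$ at $t=0$ and
\begin{gather*}
|u-u_*-t|\le(d+|t|)/8,\qquad|w|\le C\sR^{-3},\\
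|a-a_0|\le C\varrho^3\sR_0,\qquad|b-b_0|\le C\varrho^3 .
\end{gather*}
They are holomorphic in the data and in $\nu$, and periodic in $\la_0$. The limits $(a^\pm,b^\pm)$ of $(a,b)$ exist. For $\nu\ne0$, with $P=-|s|^{-1}\log r$, the forms
\begin{equation}\label{exact}
\big((L-1)\,d\la+i\xi\,d\eta+P\,d\tau\big)\big|_{t=\pm0}-ib^\pm da^\pm
\end{equation}
are exact.
\end{lemma}

\begin{proof}
Consider the ball of continuous functions defined by the weighted supremum bounds
\begin{equation}\label{ball2}
|u-u_*-t|<\frac{d+|t|}4,\quad|w|<2C_1\sR^{-3},\quad|a|<3\varrho\sR_0,\quad|b|<3\varrho .
\end{equation}
There $\eta,\xi=O(\varrho)$, $\delta/\sR\lesssim q^{1/2}$ and $|\eps|\sR^{-3}\lesssim q^2\sR_0$. So \eqref{alg} is a contraction for $(L,r)$ near $(1,\rho)$, and it determines $L$ and $r$ holomorphically. Set
\[
\epsilon=\sR_0^{-1}\sup|\gamma-1|+|s\nu|\sR_0^{-2}\lesssim\varrho^2 .
\]
Equations \eqref{eom}, \eqref{alg} and \eqref{tauw} give
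\begin{equation}\label{est}
\begin{gathered}
L-1=O(\eps\sR^{-3}),\qquad|r/\rho-1|+|\om\dot u-1|\lesssim\epsilon\sR_0/\sR,\\
\dot\la=1-\frac{\vs+O(\epsilon)}{\om\rho^2}+O(\eps\sR^{-3}),\qquad|\om\dot w|\lesssim(1+\sR^{1/2})\sR^{-5},\\
\om\dot a=ca+O(\nu\chi\sR^{-3}),\qquad\om\dot b=-cb+O(\nu\chi^{-1}\sR^{-3}),
\end{gathered}
\end{equation}
where
\[
c=i\vs(\om\dot u/\rho^2-\gamma/r^2)=O\big(\epsilon\sR_0(\sR^{-3}+\sR^{-2})\big).
\]
In particular $\dot\la=1+O(q)$ and $\int|c|\,dt\lesssim\epsilon$. The constant in the bound for $\dot w$ does not depend on $C_1$ once $\varrho$ is small.

The derivative with respect to the parameter $t$ is $\om/\dot\la$ times the dot derivative. Define an operator by integrating the equations for $u,a,b$ from $t=0$, and the equation for $w$ from $t=\pm\infty$ with value $0$. By \eqref{ints}, its image satisfies $|w|\le C_1\sR^{-3}$ for a suitable absolute $C_1$. It also satisfies
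\[
|u-u_0-t|\lesssim\varrho^2|t|,\qquad|a-a_0|\lesssim(\varrho^3+q)\sR_0,\qquad|b-b_0|\lesssim\varrho^3+q .
\]
So the Earle--Hamilton theorem applies. By uniqueness, the solutions for nearby $u_*$ agree.

Between $0$ and $t$, the pull-back of $\vartheta$ changes by the differential of the action. Let $t\to\pm\infty$. Since $du/dt=1+O(1/\sR)$, we have $u=t+O(|t|^{1/3})$ and $r=\rho(t)+O(1)$. Cauchy's estimates in the data give $dr=O(1)$, so $y\,dr\to0$. Also $L\to1$ and $\chi\to-1$. Hence the pull-back of $\vartheta$ tends to $d\la_0+ib^\pm da^\pm$. A locally uniform limit of exact forms is exact, and $|s|^{-1}y\,dr-P\,d\tau=-d(P\tau)$. This proves the last claim.
\end{proof}

For $u_0=u_*=0$ and real data, the half-orbits are real by uniqueness. They start on $\Sigma$, and $\pm y>0$ because $du/dt>0$. The maps $z^\pm=a^\pm$ are $C^1$-close to the identity on $|z|<\varrho/2$, by Cauchy's estimates. This proves (P).

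\subsection{The twist}

The map $f_0$ is holomorphic and bounded for $z$ and $\nu$ in fixed complex neighborhoods of $0$. It is the identity for $\nu=0$. By Section \ref{sec:first},
\[
f_0=\mathrm{id}+\nu X+O(\nu^2),\qquad X=i\int_\RR\partial_{\tilde\xi}\tilde V\,dU ,
\]
where the integral is taken along the parabola, with $L=1$ and $\tilde\la=\om U$. For real $z$, the terms beyond $V_2$ in \eqref{quad} contribute $O(\delta)$. The nonzero harmonics in $\tilde\la$ contribute $O(1/\om)$, by one integration by parts.

For the remaining term we use $r^{-3}dU=\gamma^{-3}(1+\cos f)\,df$. The terms $x^2$ and $\bar x^2$ carry factors $e^{\pm2if}$, so they integrate to zero. With $I=|z|^2$, the squared eccentricity is $2I-I^2$, and the mean of $|x|^2$ is $1+3I-\frac32I^2$. Therefore
\[
X=i\phi'(I)z+O(\om^{-2/3}),\qquad\phi(I)=\frac\pi2\,\frac{1+3I-\frac32I^2}{(1+sI)^3}.
\]
By Vitali's theorem, the error tends to zero with all its derivatives. On the range \eqref{srange}, both
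\[
\phi'(0)=\tfrac{3\pi}2(1-s)\qquad\text{and}\qquad\phi''(0)=\pi\big(6s^2-9s-\tfrac32\big)
\]
are bounded away from zero. This is why we treated $|\Theta|\le3L_0$ and $|\Theta|>3L_0$ differently.

It follows that $f_0$ has a fixed point of size $O(\om^{-2/3})$. By \eqref{exact}, $f_0$ preserves area. The fixed point is elliptic, with rotation angle $\nu(\phi'(0)+o(1))$. In the Birkhoff normalization to order three, the divisors have modulus $\asymp\nu$ and the terms to be removed are $o(\nu)$. So there is an analytic area preserving coordinate $\zeta=z+o(1)$, centered at the fixed point, in which
\[
f_0(\zeta)=\zeta e^{i\nu(\alpha_0+\alpha_1|\zeta|^2)}+O(\nu|\zeta|^4),\qquad\alpha_1=\phi''(0)+o(1).
\]
Let $A>0$ be the small absolute constant of Lemma \ref{lem:belt} below. Put
\[
I_0=A/\om,\qquad\zeta=\sqrt{I_0(2+J)}\,e^{ig},\qquad\kappa=\nu\alpha_1I_0,\qquad\alpha=\nu\alpha_0+2\kappa .
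\]
In the variables $(g,J)$, the remainder is $O(\nu\om^{-3/2})=o(\kappa)$ in $C^1$. This gives the formula for $f_0$ in item 2. The exactness in item 1 follows from \eqref{exact} at $\tau=0$. Since $\om^{-2/3}=o(\om^{-1/2})$, we also have
\begin{equation}\label{ann}
\om|z^-|^2=A(2+J)+o(1)\qquad\text{on }\mathbb A .
\end{equation}

\subsection{The Beltrami equation}

We return to the true value $\nu=\mu/\om$. Fix an absolute constant $k_0\ge 10$ such that Lemma \ref{lem:half} applies whenever $d\ge k_0/\om$, and take $u_0=u_*$. After rescaling $a$ by $\sR_0$, the map $(a_0,b_0)\mapsto(a^-,b^+)$ is close to the identity. So we may prescribe $(a^-,b^+)=(\sa,\sfb)$ in the polydisc
\[
\mathcal P=\{|\sa|,|\sfb|<\varrho\om^{-1/2}\}.
\]
The two half-orbits then form a broken orbit, along which $\la,u,a,b$ are continuous. Let $[\,\cdot\,]$ denote the incoming value minus the outgoing value at the break. Subtracting the two forms \eqref{exact}, we obtain a function $\Delta$ with
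\begin{equation}\label{dDelta}
d\Delta=[L]\,d\la_0+[P]\,d\tau-ib^-d\sa-ia^+d\sfb .
\end{equation}

Put $\Phi(u)=\om u+i\log\chi$. Then $\Phi'=\om-\vs\rho^{-2}=\om(1+O(q))$, and $\Phi(u_*)$ is imaginary. For real $\la_0$ and $d\ge k_0/\om$, the variable
\[
\sigma=\la_0-\Phi(u_*)
\]
identifies the set of pairs $(\la_0,u_*)$ with a straight cylinder $Z\subset\CC/2\pi\ZZ$. The two circles $u_*=\pm i(1/3-2k_0/\om)$ become $\Im\sigma=\mp B$, with $B=\om/3+O(\log\om)$. They lie at distance at least $1$ from $\partial Z$.

\begin{lemma}\label{lem:belt}
\begin{enumerate}
\item For fixed $(\sa,\sfb)\in\mathcal P$, we have on $Z$
\[
|\partial_{\bar\sigma}\Delta|\lesssim\om^{-1/3}|\partial_\sigma\Delta|,\qquad|\partial_\sigma\Delta|\lesssim\mu\om^{-1/2}.
\]
\item Fix $A>0$ small enough, and let $\om|\sa|^2,\om|\sfb|^2\in[A/2,4A]$. On the circle $\Im\sigma=\mp B$, the Fourier coefficient of $\Delta$ of index $\pm1$ has modulus $\gtrsim\mu\om^{-1/2}$.
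\end{enumerate}
\end{lemma}

\begin{proof}
We first improve the bound on $\epsilon$, again for $\vs\Im u_*\ge0$. In \eqref{est}, integrate the equation for $a$ from $-\infty$ and the equation for $b$ from $+\infty$. This gives $|a|\lesssim\om^{-1/2}$ and $|b|\lesssim\om^{-1/2}+\mu$. Also $|L-1|\lesssim\mu\om^{-1/2}$. Since $|s|\mu\le\om^{-1/3}$ by \eqref{rel}, we get $|\gamma-1|\lesssim\om^{-5/6}$. Hence \eqref{est} holds with $\epsilon\lesssim\om^{-1/3}$, for these $a,b$ and for every $w$ allowed by \eqref{ball2}. A second integration gives
\begin{equation}\label{thin}
a=\sa+O(\om^{-5/6})\qquad\text{along the broken orbit.}
\end{equation}

\emph{Item 1.} At the break, fix $(\la,\tau,\eta,\xi)$ and let $w$ vary in the disc of radius $2C_1\sR_0^{-3}$. By \eqref{est}, $V$ varies by $O(\om^{-1/3}\sR_0^{-3})$. So $dV/dw=O(\om^{-1/3})$ on the disc of half that radius, which contains both values of $w$. By \eqref{alg},
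\begin{equation}\label{Lw}
dL/dw=-\eps\big(1+O(\om^{-1/3})\big).
\end{equation}
The variable $P$ is conjugate to $\tau$, so $\dot\la\,dL+\dot\tau\,dP=dH=0$ along this family. By \eqref{est}, $\dot\la/\dot u=\Phi'(u_*)(1+O(\om^{-1/3}))$. Integrate along the segment which joins the two values of $w$. Together with \eqref{dDelta}, this gives
\[
d\Delta=[L]\big(d\la_0-(1+O(\om^{-1/3}))\,d\Phi\big)=[L]\big(d\sigma+O(\om^{-1/3})\,d\Im\sigma\big)
\]
on $Z$. Since $|[L]|\lesssim\mu\om^{-1/2}$, item 1 follows.

\emph{Item 2.} We treat $u_*=i(1/3-2k_0/\om)$. The other circle is treated by the complex conjugate computation, which exchanges $\eta$ and $\xi$. Since $L\to1$ at both ends of the broken orbit,
\begin{equation}\label{jump}
\frac{\partial_{\la_0}\Delta}{\mu\om^{-1/2}}=\frac{[L]}{\eps\om^{3/2}}=\int_\RR\om^{-3/2}V_\la\frac{d\la}{\dot\la}.
\end{equation}
The integrand is $O((1+|\la-\la_0|)^{-3/2})$. So we may pass to the limit under the integral along any sequence of parameters with $\om\to\infty$.

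Put $\Upsilon=2i\om(u-i/3)$. For bounded $\la-\la_0$ we have $\om\rho^2=\Upsilon+o(1)$ and $\chi^\vs=\frac\rho2(1+o(1))$. By \eqref{est}, $\Upsilon$ converges to the solution of
\[
2i\,d\la=(1-\vs/\Upsilon)\,d\Upsilon,\qquad\Upsilon(\la_0)=4k_0 .
\]
This solution describes a path which does not depend on $\la_0$. The path runs from $-i\infty$ to $i\infty$ and passes to the right of $0$. Along it, $e^{i(\la-\la_0)}$ is a nonzero constant times $e^{\Upsilon/2}\Upsilon^{-\vs/2}$.

Moreover $r/\rho\to1$, $L\to1$ and $\delta/r\to0$. By \eqref{thin} and its analogue for $b$, along a subsequence,
\[
(\eta,\xi)\to(\mathsf c\Upsilon^{-1/2},0)\quad\text{if }\vs=1,\qquad(\eta,\xi)\to(0,\mathsf c\Upsilon^{-1/2})\quad\text{if }\vs=-1 .
\]
Here $\mathsf c$ is the limit of $2\sqrt\om\,\sa$, respectively of $2\sqrt\om\,\sfb$. Hence the first Fourier coefficient of \eqref{jump} tends to a nonzero constant times
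\[
\mathcal F_\vs(\mathsf c)=\int V_2^{[1]}(\eta,\xi)\,e^{\Upsilon/2}\Upsilon^{-(3+\vs)/2}\,d\Upsilon ,
\]
where $V_2^{[1]}$ is the coefficient of $e^{i\la}$ in $V_2$ at $L=1$. The classical expansion
\[
x=e^{i\la}+\tfrac1{\sqrt2}\,(\xi e^{2i\la}-3\eta)+O_2(\eta,\xi)
\]
gives
\[
V_2^{[1]}=-\tfrac{9\sqrt2}8\,\eta-\tfrac{\sqrt2}4\,\xi+O_2(\eta,\xi).
\]
So $\mathcal F_\vs$ is holomorphic near $0$, and $\mathcal F_\vs'(0)$ is a nonzero multiple of $\int e^{\Upsilon/2}\Upsilon^{-2-\vs/2}d\Upsilon$. Along the path, $\operatorname{Re}\Upsilon=O(\log|\Upsilon|)$, so it can be deformed to a vertical line. By Hankel's formula the integral equals $2\pi i\,2^{-1-\vs/2}/\Gamma(2+\vs/2)$, where $\Gamma$ is Euler's function. This is not zero. Therefore, if $A$ is small, neither $\mathcal F_1$ nor $\mathcal F_{-1}$ vanishes on $2A\le|\mathsf c|^2\le16A$. Item 2 follows.
\end{proof}

The functions $\mathcal F_{\pm1}$ contain no masses. This is why equal masses are not exceptional here.

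\subsection{End of the proof of Theorem \ref{thm:split}}

Formula \eqref{Lw} at $u_*=0$ shows that both graphs lie in one chart $(\la,L,z)$. This completes item 1.

We now use the measurable Riemann mapping theorem and Stoilow's factorization \cite[Chapter 5]{AIM}. \emph{Let a $C^1$ function on a domain of $\CC\setminus\{0\}$ satisfy $|\bar\partial\Delta|\le k|\partial\Delta|$ with $k<1$. Then $\Delta=F\circ\psi$, where $F$ is holomorphic and $\psi$ is a $\frac{1+k}{1-k}$-quasiconformal homeomorphism of the sphere which fixes $0,1,\infty$.} By compactness, such homeomorphisms tend uniformly to the identity as $k\to0$.

Apply this in the variable $e^{i\sigma}$, for fixed $(\sa,\sfb)\in\mathcal P$. We get $\Delta=F\circ\psi$ in the interior of $Z$, where $\psi$ is a homeomorphism of $\CC/2\pi\ZZ$ with $\psi(0)=0$. Normalizing at any other point $\sigma'$, we see that
\[
\psi(\sigma'+\sigma)=\psi(\sigma')+\sigma+o(1)\qquad\text{for }|\Im\sigma|\le2,
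\]
uniformly in $\sigma'$. Hence $B_\pm=\mp\Im\psi(\mp iB)$ equals $(1/3+o(1))\om$.

The function $F=\sum F^{[k]}e^{ik\sigma}$ is holomorphic on $-B_+\le\Im\sigma\le B_-$. By the Lipschitz bound in Lemma \ref{lem:belt}, for real $\la$,
\[
F(\psi(\mp iB)+\la)=\Delta(\mp iB+\la)+o(\mu\om^{-1/2}).
\]
Computing the Fourier coefficients on these two circles gives
\[
|F^{[\pm k]}|\lesssim\mu\om^{-1/2}e^{-kB_\pm},\qquad k\ge1 .
\]
Under the hypothesis of item 2 of Lemma \ref{lem:belt}, it also gives $|F^{[\pm1]}|\gtrsim\mu\om^{-1/2}e^{-B_\pm}$.

Now restrict to $u_*=0$, where $\sigma=\la$ is real and $\psi(\la)=\la+o(1)$. On all of $\mathcal P$ we obtain
\begin{equation}\label{upper}
|\Delta(\la)-\Delta(0)|\le\mu e^{-(1/3-o(1))\om}.
\end{equation}
Under the hypothesis of item 2 of the lemma, we obtain $|F^{[\pm1]}|\ge\mu e^{-0.34\om}$ and
\begin{equation}\label{lower}
\Delta(\la)=F^{[0]}+F^{[1]}e^{i\la}+F^{[-1]}e^{-i\la}+o\big(|F^{[1]}|+|F^{[-1]}|\big).
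\end{equation}

By \eqref{dDelta}, $\Delta(\la;\sa,\sfb)$ is a generating function of $f_\la$. So \eqref{upper} and Cauchy's estimates on $\mathcal P$ give the bound for $f_\la-f_0$. Only powers of $\om$ are lost, and $\mathbb A$ is well inside $\mathcal P$ because $A$ is small. This completes item 2 of the theorem.

Next, $D(\la,z^-)=\partial_\la\Delta(\la;\sa,\sfb)$ with $\sa=z^-$ and $\sfb=\overline{f_\la(z^-)}$. By \eqref{ann}, these values satisfy the hypothesis of item 2 of the lemma. Cauchy's estimate in $\la$ gives $\partial_\la^2\Delta=O(\mu)$. Interpolating with \eqref{upper}, we get $|\partial_\la\Delta|\le\mu e^{-0.16\om}$ on $\mathcal P$.

Along a path as in item 3, the pair $(\sa,\sfb)$ varies by $O(e^{-0.3\om})$. By Cauchy's estimates, freezing it changes $D$ by $O(\mu e^{-0.45\om})$. So the integral of $D$ has the form \eqref{lower}. Since this integral is real, item 3 follows with $N=2|F^{[1]}|$. \qed

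\section{The planetary regime: Proof of Theorem \ref{thm:plan}}\label{sec:plan}

Under the hypotheses of the theorem, $\Theta/L_0$ is small. By \eqref{rel}, the parameters $(s,\om,\delta,\sigma_0,\mu)$ are close to the base value $(-1,\beta^{-3},\beta^2,0,0)$. In this section $o(1)$ refers to convergence to this value.

\subsection{The Melnikov potential}

At the base value, with $L=1$, the vectors $x=Q_1/a_*$ and $X=Q_2/a_*$ solve the Kepler problem with unit constant. We now view them in a fixed frame. The point $X$ describes a parabola with angular momentum $-\Gamma/\beta$. It passes its pericenter at $t=0$, at polar angle $0$. The point $x$ describes an ellipse with semimajor axis $1$, angular momentum $\Gamma>0$, eccentricity $e=\sqrt{1-\Gamma^2}$, pericenter angle $\varpi$ and mean anomaly $\ell+t$. Away from collisions, the function
\[
\LL(\ell,\Gamma,\varpi)=\int_\RR\Big(\frac1{|X-x|}-\frac1{|X|}-\frac{x\cdot X}{|X|^3}\Big)dt
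\]
is analytic. Its integrand is $\om^{-2}V$. By Section \ref{sec:first}, one passage changes $(L,\Gamma,\varpi)$, to first order, by $\mu(\LL_\ell,\LL_\varpi,-\LL_\Gamma)$.

\begin{lemma}\label{lem:log}
There is $\Gamma_0\in(0,1)$ with the following properties. On the circle $(\Gamma,\varpi)=(\Gamma_0,\pi)$, exactly two phases $\ell$ lead to collision. For every nonzero constant vector $Y$, the derivative $Y\LL$ is unbounded above and below on the rest of this circle.
\end{lemma}

\begin{proof}
\emph{The collision phases.} The conics meet at the polar angles $\varphi$ which solve
\[
\Psi(\varphi):=\beta^2\cos\varphi-e\cos(\varphi-\varpi)=1-\beta^2 .
\]
For $\varpi=\pi$ and small $\Gamma$ there are two simple roots $\varphi=\mp\varphi_0$, where $\cos\varphi_0=(1-\beta^2)/(e+\beta^2)$ and $0<\varphi_0\le\pi/2$. They give two collision surfaces $\ell=\ell_\pm(\Gamma,\varpi)$. Reflection combined with time reversal acts by $(\ell,\varpi)\mapsto(-\ell,2\pi-\varpi)$ and exchanges these surfaces. So $\ell_+-\ell_-$ is even in $\varpi-\pi$. At $\varpi=\pi$, Kepler's second law gives
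\[
\ell_+=-\ell_-=\Gamma^3\int_0^{\pi-\varphi_0}\frac{df}{(1+e\cos f)^2}-\frac{\Gamma^3}{\beta^3}\int_0^{\varphi_0}\frac{df}{(1+\cos f)^2}.
\]
As $\Gamma\to0$ we have $\tan(\varphi_0/2)\to\beta$, and hence $\Gamma^{-3}\ell_+\to(\beta^{-1}-1)^3/6$. If $\beta=1$, then $\varphi_0=\pi/2$, and $\ell_+>0$ because $e<1$. So in all cases $\ell_+$ is positive for small $\Gamma$ and tends to $0$. We can therefore choose $\Gamma_0$ such that, at $(\Gamma_0,\pi)$,
\begin{equation}\label{generic}
0<\ell_+-\ell_-<2\pi,\qquad\partial_\Gamma(\ell_+-\ell_-)\ne0,\qquad\partial_\varpi(\ell_+-\ell_-)=0 .
\end{equation}

\emph{The relative speed.} Let $w_\pm(\Gamma,\varpi)$ be the value of $|\dot X-\dot x|$ at the two collisions. We claim that
\begin{equation}\label{speed}
\partial_\varpi w_+=-\partial_\varpi w_-\ne0\qquad\text{at }(\Gamma_0,\pi).
\end{equation}
The equality follows from the symmetry. At a collision the vector $\dot x+\beta\dot X$ is radial, with radial component $\Psi'(\varphi)/\Gamma$. There,
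\[
\Psi'^2=\beta^4+e^2-2e\beta^2\cos\varpi-(1-\beta^2)^2 ,
\]
which is stationary at $\varpi=\pi$. The two Kepler energies give
\[
|\dot x+\beta\dot X|^2+\beta w_\pm^2=(1+\beta)\big(2(1+\beta)/|X|-1\big).
\]
So it suffices that the collision radius $|X|=\Gamma^2\beta^{-2}/(1+\cos\varphi)$ has a nonzero derivative in $\varpi$. This holds because $\sin\varphi\ne0$ and $\partial_\varpi\varphi=e\sin(\varphi-\varpi)/\Psi'\ne0$.

\emph{The singularity.} Near one of the collisions, let $b(\ell,\Gamma,\varpi)$ be the signed distance of closest approach. It is analytic, and $\partial_\ell b\ne0$ because the conics cross transversally. The Morse lemma with parameters gives a time variable $t_1$ with $|X-x|^2=b^2+t_1^2$. Write
\[
dt=(j_0+j_1t_1+O(t_1^2))\,dt_1 ,
\]
where $j_0=1/w_\pm$ on $\{b=0\}$. Integrate over a fixed symmetric interval in $t_1$. The term $j_1$ drops out, and the remainder contributes a function with bounded gradient. Thus
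\[
Y\LL=-2j_0\,\frac{Yb}b-2(Yj_0)\log|b|+O(1).
\]
If $Y$ is transverse to one of the collision surfaces, the first term is unbounded in both directions and dominates. Otherwise, by \eqref{generic}, $Y$ has no $\Gamma$-component and has a nonzero $\varpi$-component. Then $Yb/b$ is bounded on the circle. By \eqref{speed}, the coefficients $Yj_0$ at the two collision phases are nonzero and have opposite signs. This proves the lemma.
\end{proof}

\subsection{A closed cycle of passages}

Let $z_0$ be the value of $z$ at $(L,\Gamma,\varpi)=(1,\Gamma_0,\pi)$. For a phase $\la$ without collision, let $\mu k^-(\la)$ and $\mu k^+(\la)$ be the first order changes of $(L,\tilde z)\in\RR^3$ along the incoming and the outgoing half of the parabola. Put $k=k^-+k^+$. This vector is the image of $\nabla\LL$ under a fixed invertible linear map.

By Lemma \ref{lem:log}, every nonzero linear function of $k$ is unbounded in both directions. By analyticity, the phases where the first component satisfies $k_1'\ne0$ form an open dense set $\mathcal O$.

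\begin{lemma}\label{lem:cycle}
There are $\la_1,\dots,\la_m\in\mathcal O$ such that $\sum_jk(\la_j)=0$, the vectors $k'(\la_j)$ span $\RR^3$, and $\sum_{i\le j}k_1(\la_i)>0$ for $1\le j<m$.
\end{lemma}

\begin{proof}
The origin is interior to the convex hull of finitely many vectors of $k(\mathcal O)$. So every point of $\RR^3$ is within a bounded distance of a finite sum of such vectors.

The vectors $k'(\la)$, $\la\in\mathcal O$, span $\RR^3$, because no nonzero linear function of $k$ is locally constant. Choose three phases with independent derivatives. As they vary slightly, the sum of their three values of $k$ fills a ball, which we may take disjoint from the plane $\{k_1=0\}$. Repeating each of the three phases many times, we fill a ball of arbitrarily large radius. This ball contains the opposite of a finite sum of vectors of $k(\mathcal O)$.

We obtain a family with zero sum in which not all $k_1(\la_j)$ vanish. Order it by decreasing $k_1$. Then the proper partial sums of $k_1$ are positive.
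\end{proof}

Choose small compact intervals $\mathcal I_j\subset\mathcal O$ centered at $\la_j$, and put $\mathcal I_{m+1}=\mathcal I_1$. By the implicit function theorem, there is $\epsilon_1>0$ with the following property.

\smallskip\noindent\textbf{(C)} If $|\mathsf q^0|,|\mathsf q^m|\le\epsilon_1$, then there are phases $\la_j^*$ in the middle halves of $\mathcal I_j$ such that the recursion $\mathsf q^j=\mathsf q^{j-1}+k(\la^*_j)$ leads from $\mathsf q^0$ to $\mathsf q^m$, and $\mathsf q^j_1\ge\epsilon_1$ for $0<j<m$.

\subsection{Construction of the excursions}

At the base value, (P) holds near $(\bigcup\mathcal I_j)\times\{z_0\}$, with $L^\pm=1$ and $z^\pm=z$. So Theorem \ref{thm:far} applies. For $\mu=0$ the motion is Keplerian, and $\cR=(L_*(T),L_*(T),z)$. By Kepler's third law,
\[
0<L_*-1\asymp T^{-2/3},\qquad |L_*'|\asymp(L_*-1)^{5/2}.
\]
By item 1 of Theorem \ref{thm:far}, $\cR$ has a uniform Taylor expansion in $\mu$, and $\partial_\mu\cR-\partial_\mu\cR_\infty\to0$ as $T\to\infty$. By Section \ref{sec:first}, at the base value and at $z=z_0$,
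\[
\partial_\mu\cR_\infty=\big(-k_1^+(\la),\ k_1^-(\hat\la),\ k_z^+(\la)+k_z^-(\hat\la)\big),
\]
where $k^\pm_z$ denotes the last two components. On $\Sigma$ introduce the coordinates $(\la,p)$, with
\[
p=\mu^{-1}(L-1,\,z-z_0)-k^-(\la)\in\RR^3 ,
\]
and put $\Lambda(T)=(L_*(T)-1)/\mu$. As long as $p$ and $\Lambda(T)$ are bounded, the excursions are described by
\begin{equation}\label{step}
p_1+k_1(\la)=\Lambda(T)+o(1),\qquad\hat p=p+k(\la)+o(1).
\end{equation}
The remainders are functions of $(\la,\hat\la,p_2,p_3)$ and are small in $C^1$. In this range $\Lambda'=O(\mu^{3/2})$. So the numbers $\Lambda(2\pi N)$, with $N$ an integer, are $o(1)$-dense in bounded subsets of $[0,\infty)$. They tend to $0$ as $N\to\infty$.

The graph $L=L^-$ is given by $p_1=o(1)$, and the graph $L=L^+$ by $p_1+k_1(\la)=o(1)$. Their hyperbolic sides are those of smaller $p_1$, as one sees at $\mu=0$.

Fix a small $\epsilon>0$, and then take the parameters close enough to the base value. Call a $C^1$ curve $p:\mathcal I_j\to\RR^3$ \emph{flat} if $|dp/d\la|\le\epsilon$. Suppose that a flat curve over $\mathcal I_j$ lies within $O(\epsilon)$ of $\mathsf q^{j-1}$, and that $|\Lambda(2\pi N)-\mathsf q^j_1|\le\epsilon$. Recall that $k_1'\ne0$ on $\mathcal I_j$. So for each $\hat\la\in\mathcal I_{j+1}+2\pi N$, the first equation in \eqref{step} has a unique solution on the curve. It satisfies $\la=\la_j^*+O(\epsilon)$ and $d\la/d\hat\la=o(1)$. By the second equation, \emph{a subarc of the curve returns to $\Sigma$ as a flat curve over $\mathcal I_{j+1}$, within $O(\epsilon)$ of $\mathsf q^j$}.

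Now take a flat curve over $\mathcal I_1$ whose value $\mathsf q^0$ at the midpoint satisfies $|\mathsf q^0|\le\epsilon_1$. Apply (C) with $\mathsf q^m=0$ and perform the $m$ steps. In the first $m-1$ steps we have $\Lambda(2\pi N)\ge\epsilon_1/2$, so these excursions have heights bounded in terms of the level. In the last step \emph{every} sufficiently large $N$ is allowed. The result is a flat curve over $\mathcal I_1$ within $O(\epsilon)$ of $0$. For small $\epsilon$ it satisfies the initial assumption again. Hence the cycle can be repeated indefinitely, and the errors do not accumulate.

Start from the constant curve $p=(-\epsilon_1,0,0)$ over $\mathcal I_1$, and take this curve as $\KK^-$. Run $n$ cycles. By item 2 of Theorem \ref{thm:far}, the last integer of the $i$-th cycle can be chosen so that the corresponding height is $R_i$ up to a bounded error.

Then apply (C) with $\mathsf q^m=(-\epsilon_1,0,0)$. Perform only $m-1$ steps, and select the point of the resulting curve with $\la=\la_m^*$. At this point $p$ is bounded and $p_1+k_1(\la)\le-\epsilon_1/2$. So it lies in a fixed compact set $\KK^+$ on the hyperbolic side of $L=L^+$.

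Finally, choose $R_*$ above the heights of all the intermediate excursions. The orbit which ends at the selected point satisfies (a), (b) and (c). This proves Theorem \ref{thm:plan}. \qed

\end{document}
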